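\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\de}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Regularity for Ladyzhenskaya's rotational model]{Everywhere regularity for Ladyzhenskaya's rotational modification of the three-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

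\begin{abstract}
We prove that every local weak solution of the three-dimensional system
\[
\de_tu+(u\cdot\nabla)u+\curl\big((\nu_0+\kappa|\omega|^{p-2})\omega\big)+\nabla\pi=g,\qquad \dv u=0,\qquad \omega=\curl u,
\]
with $p\ge 11/5$ and $\nu_0\geq0$ has locally H\"older continuous vorticity. This is the whole range in which the energy is critical or subcritical. It contains the rotational model proposed by Ladyzhenskaya in 1967 ($p=4$) and the Baldwin--Lomax turbulence model ($p=3$). For Ladyzhenskaya's model, all weak solutions are smooth in space in the interior, and smooth periodic data of any size produce a unique global smooth solution.
\end{abstract}
\maketitle

\noindent\textbf{2020 Mathematics Subject Classification.} Primary: 35Q35, 35B65; Secondary: 35K65, 76A05, 76F65.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Problem}
Let $\Omega\subset\R^3$ be open, $0<T<\infty$ and $\Omega_T=\Omega\times(0,T)$. We consider an incompressible fluid whose viscosity depends on the vorticity $\omega=\curl u$:
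\begin{equation}\label{eq:main}
\de_tu+(u\cdot\nabla)u+\curl S(x,\omega)+\nabla\pi=g,\qquad \dv u=0\qquad\text{in }\Omega_T,
\end{equation}
where
\begin{equation}\label{eq:law}
S(x,\xi)=\nu(x,|\xi|)\,\xi,\qquad \nu(x,s)=\nu_0+\kappa(x)s^{p-2}.
\end{equation}
Our standing assumptions are that $\nu_0\ge0$, that $\kappa:\Omega\to(0,\infty)$ is locally Lipschitz, that $g$ and $\nabla g$ are locally bounded, and that
\[
p\geq\tfrac{11}{5}.
\]
The question is whether the vorticity of a weak solution can become singular.

\subsection{The Context}
Ladyzhenskaya \cite{Lad67,Lad69} proposed several modifications of the Navier--Stokes equations in which the viscosity grows with the velocity gradient, and proved that their initial-boundary value problems have unique global weak solutions. One of them is \eqref{eq:main} with $p=4$, $\nu_0>0$ and constant $\kappa$. With $p=3$ and $\kappa$ proportional to the square of the distance to the wall, \eqref{eq:main} is the turbulence model of Baldwin and Lomax \cite{BL78}, also called the rotational Smagorinsky model. Weak solutions with such degenerate weights were constructed by Berselli and Breit \cite{BB} in the steady case. Berselli, Kaltenbach, Lewandowski and R\r{u}\v{z}i\v{c}ka \cite{BKLR} treated the unsteady case with $\nu_0=0$ and powers of the distance below two.

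The exponent $11/5$ is dictated by scaling. If $\nu_0=0$, $g=0$, $\kappa$ is constant and $p<3$, the system is invariant under $u\mapsto\lambda^au(\lambda x,\lambda^{1+a}t)$ with $a=\frac{p-1}{3-p}$. This map preserves the kinetic energy exactly when $p=11/5$. For smaller $p$ the energy is supercritical, as it is for the Navier--Stokes equations.

Most of the regularity theory has been developed for the companion model, in which the viscosity depends on the symmetric gradient. For $p\geq11/5$ it provides existence by monotonicity \cite{Lio69}, square integrable second derivatives in the periodic case \cite{MNRR}, and time regularity and uniqueness for regular data \cite{BEKP,BKP}. H\"older continuity of the velocity gradient is known in two dimensions \cite{KMS}. In three dimensions there are partial regularity results \cite{Ser99}, while boundedness of the gradient is still recorded as open in \cite{Rel26}. For the rotational model \eqref{eq:main} in three dimensions, boundedness of the vorticity for large data was, to our knowledge, not known for any $p$.

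Without the time derivative and the convective term, and with constant pressure and $g=0$, the system falls under Uhlenbeck's theory for differential forms \cite{Uhl77}; see also \cite{Ham92,Sil19}. DiBenedetto and Friedman \cite{DF85} proved the corresponding parabolic result for the $p$-Laplace system. These are the closest precedents for our method.

\subsection{Main Ideas}
Taking the curl of \eqref{eq:main} gives
\begin{equation}\label{eq:vort}
\de_t\omega+\curl\big(\curl S(x,\omega)-f\big)=0,\qquad\dv\omega=0,
\end{equation}
with $f=u\times\omega+g$. We regard \eqref{eq:vort} as a system of porous medium type for $\omega$. There are three difficulties.
\begin{itemize}
\item[1.] The system is strongly coupled, because $\dv S(x,\omega)\neq0$.
\item[2.] At $p=11/5$ the convective term is critical, and the energy does not place $f$ in $L^2$.
\item[3.] If $\nu_0=0$, the diffusion degenerates where $\omega\approx0$.
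\end{itemize}

For the first, the constraint $\dv\omega=0$ gives the coupling a sign, and $|\omega|$ is a subsolution of a scalar equation in divergence form. This is a parabolic version of Uhlenbeck's computation \cite{Uhl77}. It allows a De Giorgi iteration in which neither the pressure nor any singular integral appears.

For the second, we estimate the increments of $u$ at dyadic scales, splitting the convective term by mollification as in \cite{CET}. The resulting recursion is superlinear, so the mere fact that the increments tend to zero improves itself to $\nabla u\in L^3_\loc$. A bootstrap in the time variable, with Gehring's lemma at the endpoint, was used in \cite{BEKP,BKP}. Ours is in the space variables and is local. The harmonic part of the pressure is separated as in \cite{Wol07}.

For the third, we use cylinders whose length is set by the size of $\omega$. While $|\omega|$ stays below its upper bound on a fixed fraction of each cylinder, that bound decays geometrically. At the first scale where this fails, $\omega$ is close to a nonzero constant and the system can be linearized. This alternative is due to \cite{Uhl77,DF85}. Its form for equations of porous medium type, where one reduces the supremum of the modulus of the solution up to a switching radius, appears in \cite{Lia21,KLP}.

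\subsection{Main Results}
Weak solutions are defined in Section \ref{sec:prel}. Our first theorem requires no initial condition, boundary condition or energy inequality.

\begin{thm}\label{thm:local}
Let $p\ge11/5$. There is $\alpha=\alpha(p)\in(0,1)$ such that every local weak solution of \eqref{eq:main}--\eqref{eq:law} has the following properties.
\begin{itemize}
\item[(i)] $\omega\in C^{\alpha,\alpha/2}_\loc(\Omega_T)$ and $u\in L^\infty_\loc(0,T;C^{1,\alpha}_\loc(\Omega))$.
\item[(ii)] If $\nu_0>0$ and $\kappa$ is smooth, then $u\in L^\infty_\loc(0,T;C^{2,\alpha/5}_\loc(\Omega))$.
\item[(iii)] If in addition $p$ is an even integer and all spatial derivatives of $g$ are locally bounded, then all spatial derivatives of $u$ are locally bounded.
\end{itemize}
\end{thm}

In particular, the theorem applies to Ladyzhenskaya's solutions of the no-slip problem and to the solutions of \cite{BKLR}, for forces as above. On the torus we obtain a global statement.

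\begin{thm}\label{thm:torus}
Let $p\geq11/5$ and $\nu_0\ge0$. Let $\kappa$ be positive and Lipschitz on $\T^3$, let $g\in L^\infty(0,T;W^{1,\infty}(\T^3))$, and let $u_0\in L^2(\T^3)$ be divergence free.
\begin{itemize}
\item[(i)] Every periodic weak solution with $u(0)=u_0$ satisfies
\[
\|\omega(t)\|_{L^\infty(\T^3)}\le C\,t^{-\frac{5}{5p-6}}\qquad(0<t<T),
\]
where $C$ depends only on $p,\nu_0,\kappa,T,\|g\|_{L^\infty}$ and $\|u_0\|_{L^2}$.
\item[(ii)] If $p>11/5$ or $u_0\in H^1(\T^3)$, there is exactly one such solution.
\item[(iii)] If $\nu_0>0$, $p$ is an even integer, $\kappa,u_0\in C^\infty(\T^3)$ and $g\in C^\infty(\T^3\times[0,T])$, then $u\in C^\infty(\T^3\times[0,T))$.
\end{itemize}
\end{thm}

Since $T$ is arbitrary, the case $p=4$ gives the following.

\begin{cor}
Ladyzhenskaya's rotational model on $\T^3$ has a unique global smooth solution for every smooth force and every smooth divergence free initial velocity.
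\end{cor}

\begin{rem}
Let $\kappa=1$ and $g=0$. The shear flow $u=(U(x_3),0,0)$ with $\nu_0U'+|U'|^{p-2}U'=x_3$ solves \eqref{eq:main} with $\pi=x_1$. For $\nu_0=0$ it shows that $\alpha\le1/(p-1)$ in Theorem \ref{thm:local}(i). For $\nu_0>0$ it shows that (iii) fails unless $p$ is even. Serrin's potential flows $u=a(t)\nabla h(x)$ with $\Delta h=0$ show that a local solution need not be continuous in time.
\end{rem}

\begin{rem}
We make no claim about regularity up to a no-slip boundary, about $p<11/5$, or about the model with the symmetric gradient.
\end{rem}

Section \ref{sec:prel} collects definitions and known tools. Section \ref{sec:cacc} contains the energy estimates, and Section \ref{sec:DG} shows that the vorticity is locally bounded. Section \ref{sec:alt} establishes the alternative described above. Theorems \ref{thm:local} and \ref{thm:torus} are proved in Sections \ref{sec:hol} and \ref{sec:torus}.

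\section{Preliminaries}\label{sec:prel}

We write $Q_r(\theta)=B_r\times(-\theta r^2,0)$, $Q_r=Q_r(1)$ and $p'=p/(p-1)$. The operators $\nabla$, $\curl$ and $\dv$ act in $x$, and $\delta_zX(x,t)=X(x+z,t)-X(x,t)$. Suprema and infima are essential. A \emph{cutoff function} in a cylinder is a nonnegative Lipschitz function that vanishes on its bottom and its lateral boundary. Unless stated otherwise, the positive constants $c,C$ depend only on $p$.

\begin{defn}\label{def:weak}
A \emph{local weak solution} of \eqref{eq:main} is a divergence free field
\[
u\in L^\infty_\loc(0,T;L^2_\loc(\Omega))\cap L^p_\loc(0,T;W^{1,p}_\loc(\Omega))
\]
such that, for all divergence free $\varphi\in C_c^\infty(\Omega_T;\R^3)$,
\[
\iint\big(-u\cdot\de_t\varphi-u\otimes u:\nabla\varphi+S(x,\omega)\cdot\curl\varphi-g\cdot\varphi\big)\,dx\,dt=0.
\]
A \emph{periodic weak solution} is a divergence free $u\in L^\infty(0,T;L^2(\T^3))\cap L^p(0,T;W^{1,p}(\T^3))$ that satisfies the same identity with $\T^3$ in place of $\Omega$.
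\end{defn}

A periodic weak solution, lifted to $\R^3$, is a local weak solution. The map $u\mapsto ru(x_0+rx,t_0+r^2t)$ preserves the form of \eqref{eq:main}--\eqref{eq:law}. In proving local statements we may therefore assume that $Q_4$ is compactly contained in the domain.

We recall some standard inequalities. For $\xi,\zeta\in\R^3$,
\begin{equation}\label{eq:mono}
\begin{aligned}
(S(x,\xi)-S(x,\zeta))\cdot(\xi-\zeta)&\ge c\,\nu(x,|\xi|+|\zeta|)\,|\xi-\zeta|^2,\\
|S(x,\xi)-S(x,\zeta)|&\le C\,\nu(x,|\xi|+|\zeta|)\,|\xi-\zeta|.
\end{aligned}
\end{equation}
For vector fields $X\in H^1$ and $Y\in H^1_0$, or for periodic $X,Y\in H^1$,
\begin{equation}\label{eq:hodge}
\int\curl X\cdot\curl Y=\int\big(\nabla X:\nabla Y-\dv X\,\dv Y\big).
\end{equation}
For $2\le q<\infty$ and $X$ periodic or compactly supported, the Calder\'on--Zygmund theorem gives
\begin{equation}\label{eq:CZ}
\|\nabla X\|_{L^q}\le Cq\,\big(\|\curl X\|_{L^q}+\|\dv X\|_{L^q}\big).
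\end{equation}
If $\dv X=0$ in $B_2$, then $-\Delta X=\curl\curl X$, and interior elliptic estimates give
\begin{equation}\label{eq:CZloc}
\|\nabla X\|_{L^q(B_1)}\le C(q)\big(\|\curl X\|_{L^q(B_2)}+\|X\|_{L^2(B_2)}\big).
\end{equation}
The same holds with $C^\alpha$, $0<\alpha<1$, in place of $L^q$. Finally, for $1\le r\le4$ the Gagliardo--Nirenberg inequality yields
\begin{equation}\label{eq:GN}
\iint_{Q_r}|X|^{\frac{5p}3}\le CE^{\frac p3}\iint_{Q_r}|\nabla X|^p+CE^{\frac{5p}6},\qquad E=\sup_{-r^2<t<0}\int_{B_r}|X|^2.
\end{equation}
The condition $p\ge11/5$ is equivalent to $2p'\le5p/3$. Hence a local weak solution belongs to $L^{2p'}_\loc\cap L^3_\loc$.

\begin{lem}\label{lem:pressure}
Let $u$ be a local weak solution, and let $B\times I\Subset\Omega_T$ with $B$ a ball and $I$ an interval. There are a function $\pi\in L^{p'}(B\times I)$ with $\nabla\pi\in L^p(I;L^1(B))$, and a field $v$ with
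\[
\dv v=0,\qquad\curl v=\omega,\qquad u-v\in L^\infty(I;C^2(\overline B)),
\]
such that
\begin{equation}\label{eq:v}
\de_tv+(u\cdot\nabla)u+\curl S(x,\omega)+\nabla\pi=g\qquad\text{in }L^{p'}(I;W^{-1,p'}(B)).
\end{equation}
\end{lem}

\begin{proof}
Choose a ball $B\Subset B'\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ on $B'$. Using the Newtonian potential, set
\[
\pi=(-\Delta)^{-1}\big(\dv\dv(\chi\,u\otimes u)-\dv(\chi g)\big).
\]
We have $\chi u\otimes u\in L^{p'}(\R^3\times I)$ and $\nabla(\chi u\otimes u)\in L^p(I;L^{2p/(p+2)})$ with $2p/(p+2)>1$. The bounds on $\pi$ follow from the Calder\'on--Zygmund theorem.

The distribution $G=g-\dv(u\otimes u)-\curl S-\nabla\pi$ belongs to $L^{p'}(I;W^{-1,p'}(B'))$ and is divergence free. Taking curls as test functions in Definition \ref{def:weak}, we see that $\de_t\omega=\curl G$. Let $t_1$ be a Lebesgue point of $u:I\to L^2(B')$, and put $v(t)=u(t_1)+\int_{t_1}^tG$. Then $u-v\in L^\infty(I;W^{-1,p'}(B'))$ has zero curl and zero divergence. It is therefore harmonic in $x$, and bounded in $C^2(\overline B)$ uniformly in $t$.
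\end{proof}

We use two results from linear theory. The first is the weak Harnack inequality of Moser and Trudinger \cite{Tru68}.

\begin{lem}\label{lem:WH}
Let $A(x,t)$ be symmetric and measurable with $\Lambda^{-1}I\le A\le\Lambda I$, and let $|h|\le\eps$. Suppose that $\psi\in L^2(-1,0;H^1(B_1))$ is bounded, nonnegative and satisfies $\de_t\psi-\dv(A\nabla\psi+h)\ge-\eps$ in $Q_1$. Then for $0<\rho<1/4$,
\[
\int_{-1+\rho}^{-2\rho}\int_{B_{1-\rho}}\psi\le C(\Lambda,\rho)\Big(\inf_{Q_\rho}\psi+\eps\Big).
\]
\end{lem}

The second is the interior Schauder theorem for systems whose coefficients are only measurable in time \cite{DZ15}. The cases $l\geq1$ follow from $l=0$ by taking difference quotients in $x$.

\begin{lem}\label{lem:Schauder}
Let $W\in L^2_tH^1_x$ be a weak solution of $\de_tW-\de_i(A^{ij}\de_jW)=\de_ih^i$ in a cylinder. Assume that $\zeta_i\zeta_jA^{ij}\xi\cdot\xi\ge\lambda|\zeta|^2|\xi|^2$ for some $\lambda>0$ and all $\xi,\zeta$. If $A^{ij},h^i\in L^\infty_tC^{l,\beta}_x$ with $l\ge0$ and $0<\beta<1$, then $W\in L^\infty_tC^{l+1,\beta}_x$ locally.
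\end{lem}

We also use fast geometric convergence \cite[Chapter I, Lemma 4.1]{DiB93}. If $a,\gamma>0$, $b>1$, $0\le Y_{j+1}\le ab^jY_j^{1+\gamma}$ and $Y_0\le a^{-1/\gamma}b^{-1/\gamma^2}$, then $Y_j\to0$.

\section{Caccioppoli Estimates}\label{sec:cacc}

\subsection{Increments of the velocity}
In this subsection $u$ is a local weak solution in a neighbourhood of $\overline{Q_4}$. The constants may depend on $u$ and on the data, but not on the increments, radii or dyadic indices. Set
\[
X(z,r)=\sup_{-r^2<t<0}\int_{B_r}|\delta_zu|^2+\iint_{Q_r}|\nabla\delta_zu|^p,\qquad m=p+4.
\]

\begin{lem}\label{lem:diff}
For $|z|\le1$ and $1\le r<R\le2$,
\[
X(z,r)+\nu_0\iint_{Q_r}|\delta_z\omega|^2\le\frac{C}{(R-r)^m}\big(|z|+\|\delta_zu\|_{L^3(Q_R)}\big)^2+C\iint_{Q_R}|\nabla u|\,|\delta_zu|^2.
\]
\end{lem}

\begin{proof}
Put $d=R-r$ and $\ell=|z|+\|\delta_zu\|_{L^3(Q_R)}$. Take $v,\pi$ from Lemma \ref{lem:pressure} on $Q_4$, and let $W=\delta_zv$. Then
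\begin{equation}\label{eq:W}
|W-\delta_zu|+|\nabla W-\nabla\delta_zu|\le C|z|\ \text{ in }Q_2,\qquad\|W\|_{L^p(Q_2)}\le C|z|,\qquad\|W\|_{L^3(Q_R)}\le C\ell.
\end{equation}
Let $\eta\le1$ be a cutoff function in $Q_{r+d/2}$ with $\eta=1$ on $Q_r$ and $|\nabla\eta|+|\de_t\eta|\le C/d$. Apply $\delta_z$ to \eqref{eq:v} and test with $\eta^2W$ up to an arbitrary time. The terms containing $\de_t\eta$ and $\delta_zg$ are at most $Cd^{-1}\ell^2$.

\emph{Viscous term.} Let $\sigma=|\omega|+|\omega(\cdot+z)|$ and $\nu_*=\nu(x,\sigma)$. The increment of $\kappa$ contributes at most $C|z|\nu_*\sigma$ to $\delta_zS$. By \eqref{eq:mono} and Young's inequality,
\[
\delta_zS\cdot\curl(\eta^2W)\ge c\,\eta^2\nu_*|\delta_z\omega|^2-C\nu_*\big(|z|^2\sigma^2+|\nabla\eta|^2|W|^2\big).
\]
By H\"older's inequality and \eqref{eq:W}, the integral of the last term is at most $Cd^{-2}|z|^2$. Moreover, $\nu_*|\delta_z\omega|^2\ge\nu_0|\delta_z\omega|^2+c|\delta_z\omega|^p$.

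\emph{Convective term.} With $u^z=u(\cdot+z)$ we have
\[
\delta_z\big((u\cdot\nabla)u\big)=(u^z\cdot\nabla)W+(u^z\cdot\nabla)(\delta_zu-W)+(\delta_zu\cdot\nabla)u.
\]
The first summand contributes $-\iint\eta\,(u^z\cdot\nabla\eta)|W|^2$, which is bounded in modulus by $Cd^{-1}\ell^2$. The second contributes at most $C\ell^2$, and the third at most $\iint_{Q_R}|\nabla u||\delta_zu|^2+C\ell^2$.

\emph{Pressure.} Since $\dv W=0$, this term is bounded by $Cd^{-1}\ell\,\|\delta_z\pi\|_{L^{3/2}(Q_{r+d/2})}$. Write $\delta_z\pi=\pi_1+\pi_2$, where
\[
\pi_1=(-\Delta)^{-1}\big(\dv\dv(\mathbf 1_{B_R}\delta_z(u\otimes u))-\dv(\mathbf 1_{B_R}\delta_zg)\big).
\]
Then $\|\pi_1\|_{L^{3/2}(Q_R)}\le C\ell$. The function $\pi_2$ is harmonic in $B_R$, and the bound on $\nabla\pi$ gives $\|\pi_2\|_{L^{3/2}(-R^2,0;L^1(B_R))}\le C\ell$. By the mean value property, $\|\pi_2\|_{L^{3/2}(Q_{r+d/2})}\le Cd^{-3}\ell$. The pressure term is therefore at most $Cd^{-4}\ell^2$.

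Finally, \eqref{eq:CZ} gives $\iint|\nabla(\eta W)|^p\le C\iint\eta^2|\delta_z\omega|^p+Cd^{-p}|z|^p$. We combine these estimates and return from $W$ to $\delta_zu$ by \eqref{eq:W}.
\end{proof}

The next proposition takes us from the critical regime to a subcritical one.

\begin{prop}\label{prop:L3}
Every local weak solution satisfies
\[
\nabla u\in L^3_\loc(\Omega_T)\cap L^\infty_\loc(0,T;L^2_\loc(\Omega)),
\]
and $\nabla\omega\in L^2_\loc(\Omega_T)$ if $\nu_0>0$. In particular, $u\in L^6_\loc(\Omega_T)$ and $f=u\times\omega+g\in L^2_\loc(\Omega_T)$.
\end{prop}

\begin{proof}
Once $\nabla u\in L^3_\loc$, the right-hand side in Lemma \ref{lem:diff} is $O(|z|^2)$, and the other assertions follow. It thus suffices to prove $\nabla u\in L^3(Q_1)$, and we may assume that $p<3$. Put
\[
\gamma=\frac{3-p}6\in\Big(0,\frac2{15}\Big],\qquad D_\sigma=Q_{1+1/\sigma},\qquad X_k=\sup_{|z|\le2^{-k}}X\Big(z,1+\frac1k\Big).
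\]
Translations are continuous in $L^3$ and in $L^{2p'}$. So Lemma \ref{lem:diff} with $r=3/2$ and $R=2$ shows that
\begin{equation}\label{eq:Xto0}
X_k\to0.
\end{equation}
Fix $k_0\ge2$ so large that two things hold for all $k\ge k_0$. First, $X_k\le1$. Second, for $\sigma\in[k,k+1]$, every spatial translate of $D_{\sigma+1/3}$ by a vector of length at most $2^{-k}$ lies in $D_\sigma$. Let $\varrho_k$ be a standard even mollifier in $x$ of radius $2^{-k}$, and define
\[
u_k=\varrho_k*u,\qquad\hat u_k=u-u_k,\qquad b_k=\big(4^kX_k^{1+\gamma}\big)^{1/3},\qquad P_k=k^{2m}+\sum_{j=k_0}^kb_j.
\]

\emph{Step 1: small scales.} As $\varrho_k$ is even, $\hat u_k=-\int\varrho_k(z)\int_0^1(\delta_{\tau z}\nabla u)\,z\,d\tau\,dz$. Hence, on $D_k$,
\[
\sup_t\int|\hat u_k|^2\le X_k,\qquad\iint|\nabla\hat u_k|^p\le X_k,\qquad\iint|\hat u_k|^p\le2^{-kp}X_k.
\]
By \eqref{eq:GN} and $X_k\le1$,
\begin{equation}\label{eq:5p3}
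\iint_{D_k}\big(|\hat u_k|^{5p/3}+|\delta_zu|^{5p/3}\big)\le CX_k^{1+p/3}\qquad\text{for }|z|\le2^{-k}.
\end{equation}
Since $p<3<5p/3$, interpolation between $L^p$ and $L^{5p/3}$ gives
\[
\iint_{D_k}|\hat u_k|^3\le C\,2^{-k\frac{5p-9}2}X_k^{1+\frac{3-p}2}\le C\,2^{-k}X_k^{1+\gamma}.
\]
The last inequality uses $p\ge11/5$. Equivalently,
\begin{equation}\label{eq:high}
\|\hat u_k\|_{L^3(D_k)}\le C2^{-k}b_k.
\end{equation}

\emph{Step 2: large scales.} We have $u_{j+1}-u_j=\varrho_{j+1}*\hat u_j-\varrho_j*\hat u_{j+1}$. By \eqref{eq:high}, $\|\nabla(u_{j+1}-u_j)\|_{L^3(D_{j+4/3})}\le C(b_j+b_{j+1})$. Summing over $k_0\le j<k$,
\begin{equation}\label{eq:low}
\|\nabla u_k\|_{L^3(D_{k+1/3})}\le C\Big(1+\sum_{j=k_0}^kb_j\Big)\le CP_k.
\end{equation}
Together, \eqref{eq:high} and \eqref{eq:low} give
\begin{equation}\label{eq:incr}
\|\delta_zu\|_{L^3(D_{k+2/3})}\le C2^{-k}P_k\qquad\text{for }|z|\le2^{-k}.
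\end{equation}

\emph{Step 3: the recursion.} Let $|z|\le2^{-k}$. By \eqref{eq:5p3} and $2p'\le5p/3$,
\[
\iint_{D_k}|\nabla\hat u_k||\delta_zu|^2\le X_k^{\frac1p}\|\delta_zu\|^2_{L^{2p'}(D_k)}\le CX_k^{\frac{11}{5p}+\frac25}\le CX_k^{1+\gamma}\le C4^{-k}P_k^3,
\]
because $\frac{11}{5p}+\frac25\ge\frac{17}{15}$. By \eqref{eq:low} and \eqref{eq:incr}, the integral of $|\nabla u_k||\delta_zu|^2$ over $D_{k+2/3}$ has the same bound. Apply Lemma \ref{lem:diff} to the cylinders $D_{k+1}\subset D_{k+2/3}$, for which $(R-r)^{-m}\le Ck^{2m}\le CP_k$. We obtain
\begin{equation}\label{eq:rec}
X_{k+1}\le C4^{-k}P_k^3,\qquad\text{and hence}\qquad b_{k+1}\le CP_k\,X_{k+1}^{\gamma/3}.
\end{equation}
By \eqref{eq:Xto0}, $b_{k+1}=o(P_k)$. Thus $P_{k+1}/P_k\to1$, and $P_k=2^{o(k)}$. The first inequality in \eqref{eq:rec} now gives $X_k\le C2^{-k}$, and then the second gives $\sum b_k<\infty$. By \eqref{eq:low}, the sequence $\nabla u_k$ is bounded in $L^3(Q_1)$.
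\end{proof}

\begin{rem}\label{rem:H1}
Let $u$ be a periodic weak solution as in Theorem \ref{thm:torus}, with $u_0\in H^1$. We can test the equation for $\delta_zu$ with $\delta_zu$ itself, with no cutoff and no pressure. On $\T^3\times(0,T)$ this gives
\[
\sup_t\int|\delta_zu|^2+\iint|\nabla\delta_zu|^p\le C|z|^2+C\iint|\nabla u||\delta_zu|^2.
\]
The preceding proof, with every $D_\sigma$ replaced by $\T^3\times(0,T)$, yields $\nabla u\in L^3(\T^3\times(0,T))\cap L^\infty(0,T;L^2)$.
\end{rem}

\subsection{The vorticity system}
We now study \eqref{eq:vort} in a cylinder $Q=B\times I$ with a given flux $f\in L^2(Q)$. For the purpose of approximation we allow $S(x,\xi)=\nu(x,|\xi|)\xi$ with
\begin{equation}\label{eq:trunc}
\nu(x,s)=a+\kappa(x)N(s),\qquad N(s)=\min\{s,K\}^{p-2}.
\end{equation}
Here $a\ge0$, $K\in[1,\infty]$, and $\kappa>0$ is Lipschitz with $|\nabla\kappa|\le L\kappa$.

\begin{defn}
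A \emph{strong solution} of \eqref{eq:vort} in $Q$ is a distributional solution $\omega\in L^2(I;H^1(B))$, which is required to be bounded if $K=\infty$.
\end{defn}

For a strong solution, $S(x,\omega)\in L^2(I;H^1(B))$ and $\de_t\omega\in L^2(I;H^{-1}(B))$. We may therefore test with any field in $L^2(I;H^1_0(B))$. Mollification in time gives the chain rule for $\de_t\Psi(x,\omega)$ whenever $\nabla_\xi\Psi$ is Lipschitz. From now on we write
\[
s=|\omega|,\qquad e=\omega/s,\qquad\mu=s\,\de_s\nu\in[0,(p-2)\nu],\qquad F=|f|+L\nu s,
\]
with $e=0$ where $s=0$. Almost everywhere, $\de_jS=T_j+(\de_{x_j}\nu)\,\omega$, where
\begin{equation}\label{eq:T}
T_j=\nu\,\de_j\omega+\mu\,e\,\de_js,\qquad e\cdot T_j=(\nu+\mu)\,\de_js,\qquad\tr T=\mu\,e\cdot\nabla s.
\end{equation}
Here $T$ is the matrix with columns $T_j$, and the last identity uses $\dv\omega=0$.

\begin{lem}\label{lem:sub}
Let $\omega$ be a strong solution, $k>0$ and $w=(s-k)_+$. Put $A=\nu I+\mu(I-e\otimes e)$, so that $\nu I\le A\le(p-1)\nu I$. There is a field $h$ with $|h|\le CF$ such that, in the sense of distributions,
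\begin{equation}\label{eq:sub}
\de_t\frac{w^2}2-\dv\big(wA\nabla w+wh\big)+\frac\nu2\,|\nabla(we)|^2\le C\,\frac{F^2}\nu\,\mathbf 1_{\{s>k\}}.
\end{equation}
Consequently, for every cutoff function $\eta$ and almost every $\tau\in I$,
\begin{equation}\label{eq:cacc}
\int_{B\times\{\tau\}}\eta^2w^2+\iint_{\{t<\tau\}}\eta^2\nu|\nabla w|^2\le C\iint_{\{t<\tau,\ s>k\}}\Big[\big(\nu|\nabla\eta|^2+\eta|\de_t\eta|\big)w^2+\eta^2\frac{F^2}\nu\Big].
\end{equation}
\end{lem}

\begin{proof}
Test \eqref{eq:vort} with $Y=\varphi\,we$, where $0\le\varphi\in C_c^\infty(Q)$. The time derivative gives $-\iint\frac12w^2\de_t\varphi$. By \eqref{eq:hodge},
\[
\int(\curl S-f)\cdot\curl Y=\int\big(T:\nabla Y-\tr T\,\dv Y\big)+\int H:\nabla Y,
\]
where the matrix $H$ collects the terms with $f$ and $\nabla_x\nu$, and $|H|\le CF$.

On $\{s>k\}$ we have $\de_j\omega=e\,\de_js+s\,\de_je$ and $e\cdot\de_je=0$. Therefore
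\[
T_j=(\nu+\mu)\,e\,\de_js+\nu s\,\de_je,\qquad\de_j(we)=e\,\de_js+w\,\de_je,\qquad\dv(we)=\frac ks\,e\cdot\nabla s.
\]
The coefficient of $\varphi$ in $T:\nabla Y-\tr T\dv Y$ is thus
\[
\nu\big(|\nabla s|^2+sw|\nabla e|^2\big)+\mu\Big(|\nabla s|^2-\frac ks(e\cdot\nabla s)^2\Big)\ge\nu\big(|\nabla s|^2+w^2|\nabla e|^2\big)=\nu|\nabla(we)|^2.
\]
The terms containing $\nabla\varphi$ add up to
\[
w\big[(\nu+\mu)\nabla s\cdot\nabla\varphi-\mu(e\cdot\nabla s)(e\cdot\nabla\varphi)\big]=wA\nabla w\cdot\nabla\varphi.
\]
Finally, $H:\nabla Y=\varphi\,H:\nabla(we)+wh\cdot\nabla\varphi$ with $h=H^{\mathsf T}e$, and $|H:\nabla(we)|\le\frac\nu2|\nabla(we)|^2+CF^2/\nu$. This proves \eqref{eq:sub}. To obtain \eqref{eq:cacc}, test \eqref{eq:sub} with $\eta^2$ up to time $\tau$, and use $|\nabla w|\le|\nabla(we)|$ and Young's inequality.
\end{proof}

Suppose now that, for some $\Lambda\ge1$,
\begin{equation}\label{eq:Lambda}
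a\le\Lambda,\qquad\Lambda^{-1}\le\kappa\le\Lambda,\qquad|\nabla\kappa|\le\Lambda.
\end{equation}
For $k\ge1$, the functions $\nu$ and $N=N(s)\geq1$ are comparable on $\{s\ge k\}$, and $|\nabla(N^{1/2}w)|\le\frac p2N^{1/2}|\nabla w|$. We apply the Sobolev inequality to $\eta N^{1/2}w$ and use \eqref{eq:cacc}. For all $k\ge1$, all cutoff functions $\eta$ and almost all $\tau$, this gives
\begin{equation}\label{eq:DG}
\begin{aligned}
&\int_{B\times\{\tau\}}\eta^2w^2+\int_{\{t<\tau\}}\|\eta^2Nw^2\|_{L^3(B)}\,dt\\
&\qquad\le C_0\iint_{\{t<\tau,\ s\ge k\}}\Big[\big(\eta^2+|\nabla\eta|^2+\eta|\de_t\eta|\big)Ns^2+\eta^2\frac{|f|^2}N\Big].
\end{aligned}
\end{equation}
The constant $C_0=C_0(p,\Lambda)$ does not depend on $K$ or on a lower bound for $a$.

When $K=\infty$, the system \eqref{eq:vort}, \eqref{eq:trunc} keeps its form under the rescaling
\begin{equation}\label{eq:scale}
\tilde\omega(x,t)=\frac{\omega(x_0+rx,t_0+\theta r^2t)}M,\qquad\tilde\nu(x,s)=\theta\,\nu(x_0+rx,Ms),\qquad\tilde f=\frac{\theta r}Mf(x_0+rx,t_0+\theta r^2t).
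\end{equation}
This leads to the following normalization.

\begin{defn}
Let $0<\eps\le1$. A strong solution in $Q_1$ with $K=\infty$ is \emph{$\eps$-normalized} if
\[
|\omega|\le1,\qquad\nu(0,1)=1,\qquad|\nabla\kappa|\le\eps\kappa,\qquad|f|\le\eps.
\]
\end{defn}

For such a solution, $\frac13s^{p-2}\le\nu\le3$ and $F\le4\eps$.

\begin{lem}\label{lem:cacc2}
Let $\omega$ be $\eps$-normalized, let $\frac12\le|\xi|\le1$, and put $Z=S(x,\omega)-S(x,\xi)$. Then $c|\omega-\xi|\le|Z|\le C|\omega-\xi|$ and
\[
\sup_{-1/4<t<0}\int_{B_{1/2}}|Z|^2+\iint_{Q_{1/2}}|\nabla Z|^2\le C\iint_{Q_1}|\omega-\xi|^2+C\eps^2.
\]
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:mono}. Since $S(x,\cdot)$ is a gradient, there is $\Psi$ with $\Psi(x,\xi)=0$ and $\nabla_\zeta\Psi(x,\zeta)=S(x,\zeta)-S(x,\xi)$. By \eqref{eq:mono}, $\Psi(x,\omega)$ is comparable to $|\omega-\xi|^2$. Fix a cutoff function $\eta\le1$ in $Q_1$ with $\eta=1$ on $Q_{1/2}$. We test \eqref{eq:vort} with $\eta^2Z$ and use $\curl S-f=\curl Z+O(\eps)$. This gives
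\[
\sup_t\int\eta^2|Z|^2+\iint\eta^2|\curl Z|^2\le C\iint_{Q_1}|\omega-\xi|^2+C\eps^2.
\]
Next, $\nabla Z=T+O(\eps)$, so \eqref{eq:T} yields
\begin{equation}\label{eq:cordes}
|\dv Z|\le\frac\mu{\nu+\mu}|T|+C\eps\le\frac{p-2}{p-1}|\nabla Z|+C\eps.
\end{equation}
By \eqref{eq:hodge}, $\|\nabla(\eta Z)\|_{L^2}\le\|\curl(\eta Z)\|_{L^2}+\|\dv(\eta Z)\|_{L^2}$. As $\frac{p-2}{p-1}<1$, the gradient arising from \eqref{eq:cordes} can be absorbed on the left.
\end{proof}

\section{De Giorgi Lemmas}\label{sec:DG}

\begin{lem}\label{lem:DG}
Suppose that $s=|\omega|$ satisfies \eqref{eq:DG} in $Q_1$ for some $K\in[1,\infty]$. Assume that $|f|\le bs$ on $\{s\ge1\}$, where
\[
\iint_{Q_1}b^6+\iint_{Q_1\cap\{s\ge1\}}(N+b^2)s^2\le\Lambda.
\]
Then $s\le C(C_0,\Lambda)$ in $Q_{1/2}$.
\end{lem}

\begin{proof}
For $k\ge1$ put
\[
k_j=k(2-2^{-j}),\qquad r_j=\tfrac12+2^{-j-2},\qquad A_j=Q_{r_j}\cap\{s\ge k_j\},\qquad Y_j=\iint_{A_j}(N+b^2)s^2\le\Lambda.
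\]
Let $w=(s-k_j)_+$, and let $\eta\le1$ be a cutoff function in $Q_{r_j}$ with $\eta=1$ on $Q_{r_{j+1}}$ and $|\nabla\eta|+|\de_t\eta|\le C2^j$. The right-hand side of \eqref{eq:DG} is at most $C4^jY_j$. By H\"older's inequality,
\[
\iint\eta^{10/3}Nw^{10/3}\le\int\|\eta^2Nw^2\|_{L^3}\Big(\int\eta^2w^2\,dx\Big)^{2/3}dt\le C(4^jY_j)^{5/3}.
\]
On $A_{j+1}$ we have $w\ge2^{-j-2}s$, so $Z_j:=\iint_{A_{j+1}}Ns^{10/3}\le C^{j+1}Y_j^{5/3}$. Since $s\ge k$ and $N\ge1$ there,
\[
Y_{j+1}\le k^{-4/3}Z_j+\|b\|_{L^6}^2\Big(\iint_{A_{j+1}}s^3\Big)^{2/3}\le k^{-4/3}Z_j+C\big(k^{-1/3}Z_j\big)^{2/3}\le C^{j+1}k^{-2/9}Y_j^{10/9}.
\]
If $k=k(C_0,\Lambda)$ is large, then $Y_j\to0$, and $s\le2k$ in $Q_{1/2}$.
\end{proof}

To apply this to a weak solution, we approximate its vorticity by strong solutions. The flux is treated as a given function, so no uniqueness theorem for \eqref{eq:main} is needed.

\begin{lem}\label{lem:approx}
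Let $u$ be a local weak solution, let $f=u\times\omega+g$, and let $Q\Subset\Omega_T$ be a cylinder. For large $j$ there are strong solutions $\omega_j$ of \eqref{eq:vort} in $Q$, with $K=\infty$, $a=\nu_0+1/j$ and flux $f_j$, such that $\omega_j\to\omega$ in $L^p(Q)$. In $Q$, the flux $f_j$ is the space-time mollification of $f$ at scale $1/j$.
\end{lem}

\begin{proof}
\emph{Step 1: localization.} Choose $Q\Subset B\times I\Subset\Omega_T$ and $\chi\in C_c^\infty(B\times I)$ with $\chi=1$ near $\overline Q$. Take $v,\pi$ from Lemma \ref{lem:pressure}. Regard $B$ as a subset of a large flat torus $\T$, and extend $\kappa|_B$ to a positive Lipschitz function on $\T$. Let $\mathbb P$ be the projection onto divergence free fields of mean zero, and put $U=\mathbb P(\chi v)\in L^p(I;W^{1,p}(\T))$. Then $\curl U=\curl(\chi v)$, which equals $\omega$ near $\overline Q$.

Since $(u\cdot\nabla)u=\frac12\nabla|u|^2-u\times\omega$, equation \eqref{eq:v} gives
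\begin{equation}\label{eq:U}
\de_tU+\curl S(x,\curl U)=\curl G+\mathbb Ph,
\end{equation}
where
\begin{align*}
G&=S(x,\curl U)-\chi S(x,\omega),\\
h&=\chi f+v\,\de_t\chi+\big(\pi+\tfrac12|u|^2\big)\nabla\chi+\nabla\chi\times S(x,\omega).
\end{align*}
By Proposition \ref{prop:L3}, both $G$ and $h$ lie in $L^{p'}$. They have compact support in $B\times I$, and $G=0$, $h=f$ near $\overline Q$. Let $G_j,h_j$ be their mollifications at scale $1/j$, and set $f_j=\curl G_j+h_j$. For large $j$, this is the mollification of $f$ in $Q$.

\emph{Step 2: the approximate problem.} Let $S_j$ be given by \eqref{eq:trunc} with $a=\nu_0+1/j$ and some $K<\infty$. We solve
\begin{equation}\label{eq:Uj}
\de_tU_j+\curl S_j(x,\curl U_j)=\mathbb Pf_j\quad\text{on }\T\times\R,\qquad U_j=0\quad\text{for }t\le\inf I.
\end{equation}
By \eqref{eq:hodge}, the operator is Lipschitz and strongly monotone on the divergence free $H^1$ fields of mean zero. So there is a unique solution \cite[Chapter 2, Theorem 1.2]{Lio69}.

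Let $\omega_j=\curl U_j$. Testing with $U_j$ gives $\iint(1+N(|\omega_j|))|\omega_j|^2\le C_j$, with $C_j$ independent of $K$. Testing the equation for $\delta_zU_j$ with $\delta_zU_j$ gives $\iint|\delta_z\omega_j|^2\le C_{j,K}|z|^2$. Hence $\omega_j$ is a strong solution with flux $f_j$ in every cylinder. Apply Lemma \ref{lem:DG} with $b=\|f_j\|_{L^\infty}$ in every unit cylinder. It gives $|\omega_j|\le C_j'$ on $\T\times\R$, with $C_j'$ independent of $K$. We choose $K\ge C_j'$. The truncation is then inactive, so \eqref{eq:Uj} holds with $S_j(x,\xi)=S(x,\xi)+\xi/j$.

\emph{Step 3: convergence.} Subtract \eqref{eq:U} from \eqref{eq:Uj} and test with $W=U_j-U$. By \eqref{eq:mono}, \eqref{eq:CZ} and Poincar\'e's inequality, with norms on $\T\times I$ and $C$ independent of $j$,
\[
\|\curl W\|_{L^p}^p\le C\Big(\tfrac1j\|\curl U\|_{L^{p'}}+\|G_j-G\|_{L^{p'}}+\|h_j-h\|_{L^{p'}}\Big)\|\curl W\|_{L^p}.
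\]
Thus $\omega_j\to\curl U$ in $L^p$.
\end{proof}

\begin{prop}\label{prop:bdd}
Let $u$ be a local weak solution. Its vorticity satisfies \eqref{eq:DG}, with $K=\infty$ and $C_0=C_0(p,\Lambda)$, in every cylinder $Q\Subset\Omega_T$ in which \eqref{eq:Lambda} holds with $a=\nu_0$. The same is true after any rescaling \eqref{eq:scale}, with \eqref{eq:Lambda} imposed on the rescaled coefficients. Moreover, $\omega$, $u$ and $f$ are locally bounded.
\end{prop}

\begin{proof}
The approximations of Lemma \ref{lem:approx}, and their rescalings, satisfy \eqref{eq:DG}. We have $\omega_j\to\omega$ in $L^p$ and $f_j\to f$ in $L^2$, and almost everywhere along a subsequence. We pass to the limit on the left by Fatou's lemma. On the right we use these convergences and $\limsup_j\mathbf 1_{\{|\omega_j|\ge k\}}\le\mathbf 1_{\{|\omega|\ge k\}}$.

By Proposition \ref{prop:L3}, $b=|u|+|g|\in L^6_\loc$ and $\omega\in L^3_\loc\cap L^p_\loc$. Lemma \ref{lem:DG} therefore shows that $\omega$ is locally bounded. By \eqref{eq:CZloc}, so are $u$ and $f$.
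\end{proof}

This argument is not quantitative, because it relies on \eqref{eq:Xto0}. Now that $\omega$ is known to be bounded, we can estimate it by the energy alone, even at $p=11/5$.

\begin{prop}\label{prop:quant}
Let $u$ be divergence free in $Q_3$. Suppose that $\omega=\curl u$ is bounded and satisfies \eqref{eq:DG} in $Q_3$ with $K=\infty$, and that
\[
|f|\le|u||\omega|+\Lambda,\qquad\sup_t\int_{B_3}|u|^2+\iint_{Q_3}|\omega|^p\le\Lambda.
\]
Then $|\omega|\le C(C_0,\Lambda)$ in $Q_{1/2}$.
\end{prop}

\begin{proof}
Let $\varphi(x)=3-|x|$. Fix a time, a point $x\in B_3$ and $r=\varphi(x)/4$. We combine the Gagliardo--Nirenberg inequality $\|X\|_{L^5}^5\le C\|X\|_{L^2}^2\|X\|_{W^{1,3}}^3$ on $B_1$ with \eqref{eq:CZloc}. After scaling, this gives
\[
\int_{B_r(x)}|u|^5\le C\int_{B_{2r}(x)}s^3+Cr^{-9/2}.
\]
On $B_{2r}(x)$ the function $\varphi$ is comparable to $\varphi(x)$. Multiplying by $\varphi(x)^5$ and integrating in $x$, we obtain from Fubini's theorem that
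\begin{equation}\label{eq:weighted}
\int_{B_3}\varphi^8|u|^5\le C\int_{B_3}\varphi^8s^3+C.
\end{equation}

Take $k=1$ and $\eta=(9+t)\varphi^4$ in \eqref{eq:DG}, and put
\[
y(t)=\int_{B_3}\eta^2w^2,\qquad J(t)=\|\eta^2w^{11/5}\|_{L^3(B_3)},\qquad G(t)=\int_{B_3}s^p.
\]
On $\{s\ge1\}$ we have $N\ge s^{1/5}$. Hence $Nw^2\ge w^{11/5}$ and
\[
|f|^2/N\le2|u|^2s^{9/5}+2\Lambda^2\le C(|u|^5+s^3).
\]
By \eqref{eq:weighted} and $s\le w+1$, inequality \eqref{eq:DG} implies
\[
y(\tau)+\int_{-9}^\tau J\,dt\le C+C\int_{-9}^\tau\int_{B_3}\eta^2w^3.
\]
By the inequalities of H\"older and Young, for every $\eps>0$,
\[
\int_{B_3}\eta^2w^3\le\Big(\int_{B_3}w^{11/5}\Big)^{2/5}y^{2/5}J^{3/5}\le\eps J+C(\eps)\,G\,y.
\]
All terms are finite, so $J$ can be absorbed. Since $\int G\le\Lambda$, Gronwall's inequality bounds $y$, and then also $\int J$ and $\iint\eta^2w^3$. Thus $\omega$ is controlled in $L^\infty(-4,0;L^2(B_2))\cap L^3(Q_2)$. By \eqref{eq:CZloc}, $u$ is controlled in $L^\infty(-1,0;L^6(B_1))$. We conclude by Lemma \ref{lem:DG} with $b=|u|+\Lambda$.
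\end{proof}

\section{Analysis near and away from the set \texorpdfstring{$\{\omega\approx0\}$}{where the vorticity vanishes}}\label{sec:alt}

In this section $\omega$ is an $\eps$-normalized solution. We write
\[
(\omega)_r=\fint_{Q_r}\omega,\qquad E(r)=\Big(\fint_{Q_r}|\omega-(\omega)_r|^2\Big)^{1/2},\qquad w=\big(s-\tfrac12\big)_+,\qquad\psi=\tfrac18-\tfrac12w^2.
\]
Direct calculation shows that
\begin{equation}\label{eq:psi}
\tfrac18(1-s)\le\psi\le\tfrac12(1-s),\qquad|\omega-2we|\le1-s.
\end{equation}
By Lemma \ref{lem:sub},
\begin{equation}\label{eq:super}
\de_t\psi-\dv(A\nabla\psi-wh)\ge c\,|\nabla(we)|^2-C\eps^2,\qquad|h|\le C\eps.
\end{equation}
On $\{s\le\frac12\}$ we have $\nabla\psi=0$, and we redefine $A=I$ there. Then $cI\le A\le CI$ throughout $Q_1$.

\subsection{Close to \texorpdfstring{$0$}{0}}

\begin{lem}\label{lem:close}
For every $\sigma\in(0,\frac1{16})$ there are $\rho,\delta_1,\eps_1\in(0,1)$, depending only on $p$ and $\sigma$, with the following property. If $\eps\le\eps_1$ and
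\begin{equation}\label{eq:alt}
|\{s\le1-\sigma\}\cap Q_1|\ge\sigma|Q_1|,
\end{equation}
then $|\omega|\le1-\delta_1$ in $Q_\rho$.
\end{lem}

\begin{proof}
Take $\rho=\sigma/12$. The cylinder $B_{1-\rho}\times(-1+\rho,-2\rho)$ omits at most a fraction $\sigma/2$ of $Q_1$. By \eqref{eq:psi} and \eqref{eq:alt}, the integral of $\psi$ over it is at least $\sigma^2|Q_1|/16$. Lemma \ref{lem:WH}, applied to \eqref{eq:super}, gives $\inf_{Q_\rho}\psi\ge c(p,\sigma)-C\eps$. Choose $\eps_1$ small and use \eqref{eq:psi}.
\end{proof}

\subsection{Away from \texorpdfstring{$0$}{0}}
If \eqref{eq:alt} fails, the modulus of $\omega$ is nearly constant. The term $|\nabla(we)|^2$ in \eqref{eq:super} then forces its direction to be nearly constant as well.

\begin{lem}\label{lem:away}
If $\eps\le\sigma<\frac1{16}$ and \eqref{eq:alt} fails, then $E(\frac12)\le C_1\sigma^{1/4}$ and $|(\omega)_{1/2}|\ge1-C_1\sigma^{1/4}$, where $C_1=C_1(p)$.
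\end{lem}

\begin{proof}
The failure of \eqref{eq:alt} implies
\begin{equation}\label{eq:small}
\iint_{Q_1}(1-s)\le2\sigma|Q_1|.
\end{equation}
We use \eqref{eq:cacc} at the levels $k=\frac12$ and $k=1-\sigma$ to get
\[
\iint_{Q_{3/4}}|\nabla w|^2\le C,\qquad\iint_{Q_{3/4}\cap\{s>1-\sigma\}}|\nabla w|^2\le C\sigma^2.
\]
The set $\{s\le1-\sigma\}$ has measure at most $\sigma|Q_1|$. Hence $\iint_{Q_{3/4}}|\nabla w|\le C\sqrt\sigma$.

Let $\eta$ be a fixed cutoff function in $Q_{3/4}$ with $\eta=1$ on $Q_{1/2}$. Testing \eqref{eq:super} with $\eta\min\{1,-t/\sqrt\sigma\}$, we find
\[
\iint_{Q_{1/2}\cap\{t<-\sqrt\sigma\}}|\nabla(we)|^2\le\frac C{\sqrt\sigma}\iint_{Q_1}\psi+C\iint_{Q_{3/4}}|\nabla w|+C\eps\le C\sqrt\sigma.
\]
Fix $0\le\varphi\in C_c^\infty(B_{1/2})$ with $\int\varphi=1$, and let $\xi(t)=\int\omega(x,t)\varphi(x)\,dx$. For $t<-\sqrt\sigma$ we use Poincar\'e's inequality for $we$, together with \eqref{eq:psi} and \eqref{eq:small}. For $t\ge-\sqrt\sigma$ we use $|\omega|\le1$. This gives
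\[
\iint_{Q_{1/2}}|\omega-\xi(t)|^2\le C\sqrt\sigma.
\]
For any constant unit vector $\mathbf a$, equation \eqref{eq:vort} yields
\[
\mathbf a\cdot\xi'(t)=-\int\big(S(x,\omega)-S(0,\xi(t))\big)\cdot\curl\curl(\varphi\mathbf a)\,dx+\int f\cdot\curl(\varphi\mathbf a)\,dx.
\]
Since $|S(x,\omega)-S(0,\xi)|\le C|\omega-\xi|+C\eps$, it follows that $\int_{-1/4}^0|\xi'|\le C\sigma^{1/4}$. This proves the bound on $E(\frac12)$. The bound on the mean then follows from \eqref{eq:small}.
\end{proof}

\begin{lem}\label{lem:excess}
There are $\vartheta\in(0,\frac14)$ and $\delta_2\in(0,1)$, depending only on $p$, with the following property. If $0<\lambda\le\delta_2$, $\eps\le\delta_2\lambda$, $|(\omega)_1|\ge\frac12$ and $E(1)\le\lambda$, then $E(\vartheta)\le\lambda/2$.
\end{lem}

\begin{proof}
\emph{Step 1: the linear system.} Let $\mathsf M=\bar\nu I+\bar\mu\,\bar e\otimes\bar e$ be a constant matrix with $|\bar e|=1$, $2^{2-p}\le\bar\nu\le1$ and $0\le\bar\mu\le(p-2)\bar\nu$. Suppose that
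\begin{equation}\label{eq:lin}
\de_tW+\curl\curl(\mathsf MW)=0,\quad\dv W=0\quad\text{in }Q_{1/2},\qquad\iint_{Q_{1/2}}|W|^2\le|Q_1|.
\end{equation}
To estimate $W$ we may mollify it, and so assume it is smooth. We have $\dv(\mathsf MW)=\bar\mu\,\de_{\bar e}(\bar e\cdot W)$ and $\bar e\cdot\de_{\bar e}(\mathsf MW)=(\bar\nu+\bar\mu)\de_{\bar e}(\bar e\cdot W)$. Hence $|\dv(\mathsf MW)|\le\frac{p-2}{p-1}|\nabla(\mathsf MW)|$. Testing with $\eta^2\mathsf MW$ and arguing as in Lemma \ref{lem:cacc2}, we get
\[
\sup_t\int\eta^2|W|^2+\iint\eta^2|\nabla W|^2\le C\iint\big(|\nabla\eta|^2+\eta|\de_t\eta|\big)|W|^2.
\]
The same inequality holds for all spatial derivatives of $W$. By Sobolev embedding and \eqref{eq:lin}, $|\nabla W|+|\de_tW|\le C$ in $Q_{1/4}$. We fix $\vartheta=\vartheta(p)$ so that every such $W$ has oscillation at most $\frac14$ on $Q_\vartheta$.

\emph{Step 2: compactness.} Suppose that the lemma fails for this $\vartheta$. For each $l$ there is then a counterexample $\omega_l$, with law $S_l$ and parameters $\lambda_l\le1/l$ and $\eps_l\le\lambda_l/l$. Put $\xi_l=(\omega_l)_1$ and
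\[
W_l=\frac{\omega_l-\xi_l}{\lambda_l},\qquad Z_l=\frac{S_l(x,\omega_l)-S_l(x,\xi_l)}{\lambda_l},\qquad\mathsf M_l=\nabla_\xi S_l(0,\xi_l).
\]
Along a subsequence, $W_l\rightharpoonup W$ in $L^2(Q_1)$ and $\mathsf M_l\to\mathsf M$, where $\mathsf M$ is as in Step 1. Also
\begin{equation}\label{eq:Wl}
\de_tW_l+\curl\big(\curl Z_l+O(1/l)\big)=0,\qquad\dv W_l=0.
\end{equation}

By Lemma \ref{lem:cacc2}, $Z_l$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on $Q_{1/2}$. So $Z_l$ and $W_l$ are bounded in $L^{10/3}(Q_{1/2})$. Furthermore,
\[
|Z_l-\mathsf M_lW_l|\le C\lambda_l|W_l|^2+C\eps_l|W_l|.
\]
This follows from Taylor's formula where $|\omega_l-\xi_l|\le\frac14$, and from $|Z_l|\le C|W_l|$ elsewhere. Therefore $Z_l-\mathsf M_lW_l\to0$ in $L^1(Q_{1/2})$, and by interpolation in $L^2(Q_{1/2})$. In particular, $W$ solves \eqref{eq:lin}.

With the spatial mollifiers $\varrho_k$ used earlier, it also follows that $\|W_l-\varrho_k*W_l\|_{L^2(Q_{1/4})}\le C2^{-k}+o(1)$ as $l\to\infty$. For fixed $k\geq3$, the sequence $\varrho_k*W_l$ is bounded in $H^1(Q_{1/4})$ by \eqref{eq:Wl}. Hence $W_l\to W$ strongly in $L^2(Q_{1/4})$. The mean square oscillation of $W$ on $Q_\vartheta$ is then at least $\frac12$, which contradicts Step 1.
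\end{proof}

\begin{prop}\label{prop:alt}
There are $\eps_0,\rho,\delta_1,\beta\in(0,1)$ and $C$, depending only on $p$, such that every $\eps_0$-normalized solution satisfies at least one of the following:
\begin{itemize}
\item[(a)] $|\omega|\le1-\delta_1$ in $Q_\rho$;
\item[(b)] $E(r)\le Cr^\beta$ for all $0<r\le1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\lambda_0=\min\{\delta_2,\vartheta^{5/2}/8\}$. Choose $\sigma<\frac1{16}$ with $C_1\sigma^{1/4}\le\lambda_0$, take $\rho,\delta_1,\eps_1$ from Lemma \ref{lem:close}, and put $\eps_0=\min\{\eps_1,\sigma,\delta_2\lambda_0\}$. If \eqref{eq:alt} holds, we have (a).

Otherwise let $r_i=\vartheta^i/2$. We claim that $E(r_i)\le2^{-i}\lambda_0$ for all $i$. For $i=0$ this is Lemma \ref{lem:away}, which also gives $|(\omega)_{r_0}|\ge\frac34$. If the claim holds up to $i$, then
\[
|(\omega)_{r_i}|\ge\tfrac34-\vartheta^{-5/2}\sum_{j<i}E(r_j)\ge\tfrac12.
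\]
The function $\omega(r_ix,r_i^2t)$ is $r_i\eps_0$-normalized, and $r_i\eps_0\le\delta_22^{-i}\lambda_0$. Lemma \ref{lem:excess} gives the claim for $i+1$. Thus (b) holds with $\beta=\log2/\log(1/\vartheta)$.
\end{proof}

\section{H\"older Regularity}\label{sec:hol}

\begin{thm}\label{thm:apriori}
There is $\alpha=\alpha(p)\in(0,1)$ with the following property. Let $\omega$ be a strong solution in $Q_1$ with $K=\infty$. Assume \eqref{eq:Lambda}, $|\omega|\le\Lambda$ and $|f|\le\Lambda$. Then
\[
\|\omega\|_{C^{\alpha,\alpha/2}(Q_{1/2})}\le C(p,\Lambda).
\]
\end{thm}

\begin{proof}
In this proof $C$ may depend on $\Lambda$. Fix $(x_0,t_0)\in Q_{3/4}$. With the constants of Proposition \ref{prop:alt}, let
\[
\lambda=\rho(1-\delta_1)^{p-1},\qquad r_i=\lambda^ir_0,\qquad M_i=(1-\delta_1)^i\Lambda,\qquad\theta_i=\frac1{\nu(x_0,M_i)},
\]
and $\mathcal Q_i=(x_0,t_0)+Q_{r_i}(\theta_i)$. We have
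\[
C^{-1}\le\theta_0\le C,\qquad\theta_i\le\Lambda M_i^{2-p},\qquad\theta_i\le\theta_{i+1}\le(1-\delta_1)^{2-p}\theta_i.
\]
In particular, $\mathcal Q_{i+1}\subset(x_0,t_0)+Q_{\rho r_i}(\theta_i)$. Fix $r_0=r_0(p,\Lambda)$ so that $\mathcal Q_0\subset Q_1$ and $\Lambda^2r_0\le\eps_0$.

Suppose that $|\omega|\le M_i$ in $\mathcal Q_i$, which is true for $i=0$. Rescale by \eqref{eq:scale} with $(M,r,\theta)=(M_i,r_i,\theta_i)$. The result is $\eps_0$-normalized, since
\[
|\tilde f|\le\Lambda^2r_iM_i^{1-p}\le\Lambda^2r_0,\qquad|\nabla\tilde\kappa|\le\Lambda^2r_i\,\tilde\kappa.
\]
If it satisfies (a), then $|\omega|\le M_{i+1}$ in $\mathcal Q_{i+1}$, and we continue. Let $l$ be the first index at which (a) fails. If there is none, set $r_l=0$.

Let $\mathcal E(r)$ be the mean square oscillation of $\omega$ on $(x_0,t_0)+Q_r(\theta_0)$, defined in the same way as $E(r)$. This cylinder lies in $\mathcal Q_i$ when $r\le r_i$. Put $\alpha_0=\log(1-\delta_1)/\log\lambda$, so that $M_i=\Lambda(r_i/r_0)^{\alpha_0}$. Then
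\[
\mathcal E(r)\le Cr^{\alpha_0}\qquad\text{for }r_l<r\le r_0.
\]
For $r\le r_l$ we have two bounds. The first is $\mathcal E(r)\le M_l\le Cr_l^{\alpha_0}$. The second comes from (b) at the index $l$:
\[
\mathcal E(r)\le C\Big(\frac{\theta_l}{\theta_0}\Big)^{1/2}M_l\Big(\frac r{r_l}\Big)^\beta\le Cr_l^{-\gamma}r^\beta,\qquad\gamma=\beta+\frac{\alpha_0(p-2)}2.
\]
A weighted geometric mean of the two eliminates $r_l$. We obtain
\[
\mathcal E(r)\le Cr^\alpha\qquad\text{for all }0<r\le r_0,\qquad\alpha=\frac{\alpha_0\beta}{\alpha_0+\gamma}\le\alpha_0.
\]
Since $C^{-1}\le\theta_0\le C$, the same estimate holds on small standard cylinders $(x_0,t_0)+Q_r$. The theorem follows from the integral characterization of parabolic H\"older spaces \cite{DaP65}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
(i) We may assume that $Q_4\Subset\Omega_T$. By Proposition \ref{prop:bdd}, $f$ is locally bounded. The approximations of Lemma \ref{lem:approx} in $Q_4$ therefore have uniformly bounded fluxes, and they are bounded in $L^p(Q_4)$. By Lemma \ref{lem:DG} with constant $b$, applied in unit cylinders, they are uniformly bounded in $Q_1$. By Theorem \ref{thm:apriori} they are bounded in $C^{\alpha,\alpha/2}(Q_{1/2})$. The limit $\omega$ thus belongs to this space. The assertion about $u$ follows from the H\"older version of \eqref{eq:CZloc}.

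(ii) By Proposition \ref{prop:L3}, $\nabla\omega\in L^2_\loc$. Let $\mathsf M=\nabla_\xi S(x,\omega)$. This matrix is symmetric, locally bounded and satisfies $\mathsf M\ge\nu_0I$. Since $\dv\omega=0$, for any constant $\Gamma$ we can write \eqref{eq:vort} as
\begin{equation}\label{eq:linearized}
\de_t\omega+\curl\Big(\sum_j\mathbf e_j\times\mathsf M\,\de_j\omega\Big)-\Gamma\,\nabla\dv\omega=\curl\big(f-|\omega|^{p-2}\,\nabla\kappa\times\omega\big),
\end{equation}
where $\mathbf e_j$ are the coordinate vectors. This is a linear system in divergence form. The quadratic form of its symbol is
\[
(\zeta\times\mathsf M\xi)\cdot(\zeta\times\xi)+\Gamma(\zeta\cdot\xi)^2=|\zeta|^2\,\mathsf M\xi\cdot\xi-(\zeta\cdot\xi)(\zeta\cdot\mathsf M\xi)+\Gamma(\zeta\cdot\xi)^2.
\]
On a given compact set, this is at least $\frac{\nu_0}2|\zeta|^2|\xi|^2$ once $\Gamma\ge\sup|\mathsf M|^2/(2\nu_0)$. Because $p-2\ge\frac15$, part (i) shows that $\mathsf M$ and the field on the right of \eqref{eq:linearized} are locally in $L^\infty_tC^{\alpha/5}_x$. Lemma \ref{lem:Schauder} gives $\omega\in L^\infty_tC^{1,\alpha/5}_x$ locally. Now (ii) follows from $-\Delta u=\curl\omega$.

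(iii) If $p$ is even, $S$ is smooth. Suppose that $\omega\in L^\infty_tC^{l,\alpha/5}_x$ locally. Then the same holds for $u$, and hence for $\mathsf M$ and the field on the right of \eqref{eq:linearized}. Lemma \ref{lem:Schauder} raises $l$ by one, and we conclude by induction.
\end{proof}

\section{The Periodic Problem}\label{sec:torus}

Let $V_p$ be the space of divergence free fields in $W^{1,p}(\T^3)$. A periodic weak solution lies in $L^{2p'}(\T^3\times(0,T))$, so $\de_tu\in L^{p'}(0,T;V_p')$. Hence $u\in C([0,T];L^2)$, and every field in $L^p(0,T;V_p)$ is an admissible test function.

Existence for every divergence free $u_0\in L^2$ is classical. The Galerkin and monotonicity argument of \cite[Chapter 2, Section 5]{Lio69} for $p\ge11/5$ requires the viscous term to be bounded, continuous, monotone and coercive on $V_p$, up to the $L^2$ norm. These properties follow from \eqref{eq:mono} and \eqref{eq:CZ}.

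\begin{proof}[Proof of Theorem \ref{thm:torus}]
(i) Testing with $u$ gives $\sup_t\|u\|_{L^2}^2+\iint|\omega|^p\le C$, with $C$ as in the statement. Fix $(x_0,t_0)$ with $0<t_0<T$, and use \eqref{eq:scale} with
\[
M=\max\big\{1,(10/t_0)^{\frac5{5p-6}}\big\},\qquad r=M^{-2/5},\qquad\theta=M^{2-p}.
\]
Then $10\theta r^2\le t_0$, so $\tilde\omega$ is defined and bounded in $Q_3$. It is the curl of $\tilde u=u(x_0+rx,t_0+\theta r^2t)/(Mr)$. Since $M^2r^5=M^p\theta r^5=1$,
\[
\sup_t\int_{B_3}|\tilde u|^2+\iint_{Q_3}|\tilde\omega|^p\le C.
\]
The viscosity $\tilde\nu=\theta\nu_0+\kappa(x_0+rx)s^{p-2}$ satisfies \eqref{eq:Lambda} uniformly in $M$. Finally,
\[
|\tilde f|\le M^{\frac{11}5-p}|\tilde u||\tilde\omega|+\|g\|_{L^\infty}\le|\tilde u||\tilde\omega|+\|g\|_{L^\infty}.
\]
Propositions \ref{prop:bdd} and \ref{prop:quant} give $|\tilde\omega|\le C$ in $Q_{1/2}$. As $\omega$ is continuous, $|\omega(x_0,t_0)|\le CM$.

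(ii) We first show that
\begin{equation}\label{eq:integrable}
\mathfrak m(t):=\|\omega(t)\|_{L^\infty}\in L^\sigma(0,T)\qquad\text{for some }\sigma>1.
\end{equation}
For $p>11/5$ this follows from (i). Let $p=11/5$ and $u_0\in H^1$. By Remark \ref{rem:H1}, $\omega\in L^3(\T^3\times(0,T))$ and $u\in L^\infty(0,T;L^6)$. This time we use \eqref{eq:scale} with
\[
M=\max\big\{1,(2/t_0)^{25/33}\big\},\qquad r=M^{-14/25},\qquad\theta=M^{-1/5}.
\]
Then $2\theta r^2\le t_0$ and $M^3\theta r^5=1$, so $\iint_{Q_1}|\tilde\omega|^3\le C$. Where $|\tilde\omega|\ge1$, we have $|\tilde f|\le b|\tilde\omega|$ with $b=\theta r(|u|+|g|)(x_0+rx,t_0+\theta r^2t)$. Moreover, $\|b\|_{L^6(Q_1)}\le C\theta r^{1/2}\le C$. Proposition \ref{prop:bdd} and Lemma \ref{lem:DG} give $\mathfrak m(t)\le Ct^{-25/33}$, which proves \eqref{eq:integrable}.

We now follow Yudovich's argument \cite{Yud63}. Let $\bar u$ be a second weak solution with the same data, and put
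\[
W=u-\bar u,\qquad y=\|W\|_{L^2}^2,\qquad Y=\|W\|_{L^4}^2\in L^1(0,T).
\]
Test the difference of the equations with $W$, and discard the viscous term by monotonicity. For $q\ge2\sigma'$, interpolation and \eqref{eq:CZ} give
\[
y'\le2\|\nabla u\|_{L^q}\|W\|_{L^{2q'}}^2\le Cq\,\mathfrak m\,y^{1-2/q}\,Y^{2/q}\le q\,G\,y^{1-2/q},\qquad G=C\,\mathfrak m\,(1+Y)^{1/\sigma'}.
\]
The function $G$ is integrable on $(0,T)$ and does not depend on $q$. If $y(t_1)=0$, it follows that $y(t)\le\big(2\int_{t_1}^tG\big)^{q/2}$ for $t>t_1$. Letting $q\to\infty$ shows that $y(t)=0$ as long as $2\int_{t_1}^tG<1$. Finitely many such steps cover $[0,T]$.

(iii) For $t<0$ put $u=u_0$ and $g=(u_0\cdot\nabla)u_0+\curl S(x,\curl u_0)$. Since $u$ is continuous in $L^2$ at $t=0$, this defines a weak solution on $\T^3\times(-1,T)$. All spatial derivatives of the extended force are bounded. By Theorem \ref{thm:local}(iii), all spatial derivatives of $u$ are bounded on $\T^3\times[0,T']$ for every $T'<T$. On this interval,
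\[
\de_tu=\mathcal P\big(g-(u\cdot\nabla)u\big)-\curl S(x,\omega),
\]
where $\mathcal P$ is the Leray projection. The time derivatives are now bounded inductively.
\end{proof}

\end{document}
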